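# Deformed Backward Recursion and the Scenario Complexity of Multistage Stochastic Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** In multistage stochastic optimization with arbitrarily dependent data, general-purpose sampling methods use a number of scenarios that is exponential in the number of stages $T$. Whether every method must do so has been an open question. We answer it for programs with finitely many decisions per stage. For a fixed number of decisions and any fixed or inverse-polynomial accuracy, the minimax number of scenarios is
$$\exp\{\Theta(T\log\log T/\log T)\},$$
both for estimating the optimal value and for acting near-optimally. The upper bound comes from a deformed backward recursion, which propagates corrections to the continuation value on an exponential scale where the recursion is linear. The lower bound holds for all adaptive algorithms and rests on two families of programs that are exactly indistinguishable from fewer scenarios. No convexity, Markov property, density or margin condition is assumed.

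## 1 Introduction

Sequential planning under uncertainty is a basic problem in operations research and statistics. A decision maker observes a data process, such as prices or demands, and acts at each of $T$ stages using the information revealed so far. When the law of the process is available only through simulation, a central measure of difficulty is the number of scenarios that must be drawn. With one stage, ordinary Monte Carlo suffices. With many stages, each decision depends on conditional expectations of later optimal values, and the sampling becomes nested.

The standard approach is sample average approximation on a conditionally sampled scenario tree. Shapiro and Nemirovski (2005) and Shapiro (2006) derive sample sizes that grow exponentially with $T$, and the former argue that multistage programs are intractable in general. Reaiche (2016) shows that such growth does occur for this particular method. Swamy and Shmoys (2012) give polynomial bounds in the black-box model when $T$ is constant. The hardness results of Dyer and Stougie (2006) concern computation and do not limit the number of samples. The exponential lower bound of Kearns et al. (2002) concerns a simulator that tests one action at a time. It does not apply here, because one scenario evaluates every decision sequence.

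A second line of work uses multilevel Monte Carlo (Heinrich, 2001; Giles, 2008). Syed and Wang (2023) obtain nearly canonical rates for repeatedly nested expectations, at a cost that remains exponential in the depth. Beck et al. (2023) and Meunier et al. (2025) obtain costs polynomial in the accuracy for discounted control problems with a fixed discount factor. Polynomial dependence on $T$ is known under additional structure, including stagewise independence with convexity and fixed dimension (Lan, 2022), overlapping transition densities (Lev-Yehudi and Indelman, 2026), and optimal stopping at fixed accuracy (Goldberg and Chen, 2018). The last of these is closest in spirit to our upper bound, since it also iterates conditional expectations of pathwise optima.

These results leave the general question unresolved in both directions. To our knowledge, no published algorithm is subexponential in $T$ for arbitrary programs with binary decisions, and no published lower bound rules out a polynomial number of scenarios for all algorithms.

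Our starting point is the Deformed Q-learning of Cheng et al. (2026). They pass a continuation value through a link function so that the upstream recursion can be handled linearly, read the result as a certainty equivalent, and bound the cost of the change by a one-sided comparison. Their goal is inference for treatment regimes. We apply the same idea to the *correction* of an upper estimate of the value, using an exponential link. Exponential transforms of Bellman equations go back to Howard and Matheson (1972) and Todorov (2007), and pathwise upper estimates are the subject of information relaxation (Rogers, 2007; Brown et al., 2010).

We make three contributions. First, we construct a deformed recursion on a scenario tree of deterministic shape and show that subexponentially many scenarios suffice. The same procedure yields a near-optimal policy.

Second, we prove a lower bound of the same order in the exponent. It applies to every algorithm, however adaptively the tree is grown. Its basic ingredient is a pair of distributions with equal low-order marginals, as in the bounded indistinguishability of Bogdanov et al. (2016).

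Finally, we determine the joint dependence on the horizon and the accuracy $\epsilon$. For a fixed number of decisions, subexponentially many scenarios suffice exactly when $\log(1/\epsilon)=o(T)$.

Section 2 describes the model and the procedure, and Section 3 states the results and their scope. All proofs are in the appendices.

## 2 Methodology

### 2.1 Model Setup

Let $\xi_1,\dots,\xi_T$ be a data process with values in standard Borel spaces and arbitrary dependence. The decision $a_t\in[A]=\{1,\dots,A\}$, with $A\ge2$, is taken after $\xi_{1:t-1}$ is observed and before $\xi_t$. Decisions do not affect the law of the data. They are evaluated by a known measurable terminal outcome
$$y(\xi_{1:T},a_{1:T})\in[0,1],$$
which is to be maximized in expectation.

After rescaling, this covers sums of bounded stage rewards. It also covers history-dependent constraints that always leave a feasible decision, since infeasible decisions can be treated as copies of a feasible one. A program with $p$ binary variables per stage has $A=2^p$.

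A *state* is a pair $s=(\xi_{1:t},a_{1:t})$, and its *height* is $h=T-t$. Write $s_0$ for the initial state. For a bounded function $f$ on states and $h\ge1$, let
$$P_af(s)=\mathbb E\big[f\big(\xi_{1:t+1},(a_{1:t},a)\big)\mid\xi_{1:t}\big].$$
The optimal value satisfies $V=y$ at height $0$, and $V(s)=\max_aP_aV(s)$ at all other heights.

The law of the data is unknown. An algorithm may submit a history $\xi_{1:t}$ to a sampler and receive an independent *draw* from the conditional law of $\xi_{t+1}$. We consider two tasks.

- $N_{\rm val}(T,A,\epsilon)$ is the smallest budget of draws with which some algorithm, for every program, estimates $V(s_0)$ within $\epsilon$ with probability at least $2/3$.
- $N_{\rm pol}(T,A,\epsilon)$ is the smallest budget with which some policy, for every program, attains $\mathbb Ey\ge V(s_0)-\epsilon$. The policy may request draws before each decision, and the budget covers the whole run.

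Counting complete scenarios instead of draws changes these quantities by at most a factor $T$, which does not affect our results.

### 2.2 Recursive Deformation

For $\tau>0$ and $Q\in\mathbb R^A$, define
$$F_\tau(Q)=\tau\log\sum_{a=1}^Ae^{Q_a/\tau}.$$
Suppose that at some state we hold an upper estimate $\bar U$ of the value, together with estimates $\bar Q_a$ for the individual decisions, and that $\bar U\ge F_\tau(\bar Q)$. If the estimates at the successor states are lowered by amounts $X'_a\ge0$, we may lower $\bar U$ by $X=\bar U-F_\tau(\bar Q-X')$. This is a nonlinear function of $X'$. Under the link $x\mapsto e^{-x/\tau}$ it becomes linear:
$$e^{-X/\tau}=\sum_a e^{(\bar Q_a-\bar U)/\tau}\,e^{-X'_a/\tau},\qquad \sum_ae^{(\bar Q_a-\bar U)/\tau}\le1.\tag{2.1}$$

The identity has two consequences. Expectations pass through it, so the deformed correction can be propagated from a single sampled successor. Moreover, the weights sum to at most one, so the $A^T$ decision sequences do not amplify an unfavorable draw. On the original scale, Jensen's inequality bounds $\mathbb EX$ below by the certainty equivalent $-\tau\log\mathbb Ee^{-X/\tau}$.

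### 2.3 Deformed Scenario Recursion

Fix an integer $\ell\ge2$ and set
$$\theta=e^{-\ell},\quad\lambda=1-\theta,\quad\beta=8\log A,\quad B=\frac{2\beta}{\theta},\quad\rho=1-\frac{\ell-1}{B},\quad m=4(\ell+1)^2.$$
Then $\beta\ge5$, $B\ge10e^\ell$ and $\rho\ge1/2$. The temperature at level $k\ge1$ and height $h$ is
$$\tau_{k,h}=\rho^{k-1}\lambda^{-h}/B.$$

A *level-$k$ call* at a history $\xi_{1:t}$ treats all $A^t$ states with that history at once, using the same draws. For each such state $s$ it returns an estimate $U_k(s)$. It also returns $Q_k(s)\in\mathbb R^A$ if $h\ge1$, and a correction $X_k(s)$ if $k\ge1$.

**Level zero.** Return $U_0=\lambda^{-h}$ and, if $h\ge1$, $Q_{0,a}=\lambda^{-(h-1)}$.

**Terminal stage** ($k\ge1$, $h=0$). Return
$$U_k=\max\{U_{k-1}-\ell\tau_{k,0},\,y\},\qquad X_k=U_{k-1}-U_k.$$
No draws are needed.

**Upstream stages** ($k\ge1$, $h\ge1$).

1. Make $m$ independent level-$(k-1)$ calls at $\xi_{1:t}$. Let $\bar U_k$ and $\bar Q_k$ be the averages of the returned $U_{k-1}$ and $Q_{k-1}$.
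2. Independently draw one $\xi_{t+1}$ and make a level-$k$ call at $\xi_{1:t+1}$. Let $X'_a$ be the correction it returns for the successor of $s$ under decision $a$.
3. With $\tau=\tau_{k,h}$, return
$$Q_{k,a}=\bar Q_{k,a}-X'_a,\qquad U_k=\max\{\bar U_k-\ell\tau,\ F_\tau(Q_k)\},\qquad X_k=\bar U_k-U_k.\tag{2.2}$$

Given a final level $K$, we estimate the optimal value by $\widehat V=\bar U_{K+1}(s_0)$, the average of $m$ level-$K$ calls. The policy $\widehat\pi$ computes $\bar Q_{K+1}(s)$ from fresh draws at the current state $s$ and chooses a maximizing decision.

## 3 Asymptotic Theory

The complexity is governed by the ratio
$$\Lambda=\frac{T}{\log(1/\epsilon)}.$$
Below, $c$ and $C$ denote positive absolute constants, and $N$ denotes either $N_{\rm val}$ or $N_{\rm pol}$.

**Assumption 3.1.** We have $A\ge2$, $0<\epsilon\le1/10$ and $\Lambda\ge\Lambda_0$, where $\Lambda_0$ is a sufficiently large absolute constant.

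**Theorem 3.1.** *Under Assumption 3.1, if $\log A\le\sqrt{\log\Lambda}$, then*
$$c\,T\log A\,\frac{\log\log\Lambda}{\log\Lambda}\ \le\ \log N(T,A,\epsilon)\ \le\ C\,T\log A\,\frac{\log\log\Lambda}{\log\Lambda}.$$

**Corollary 3.1.** *Fix $A\ge2$, and let $T\to\infty$ with $\epsilon=\epsilon_T\le1/10$.*

*(a) If $\epsilon\ge\exp(-T^{1-\delta})$ for a fixed $\delta>0$, then $\log N=\Theta(T\log\log T/\log T)$.*

*(b) We have $\log N=o(T)$ if and only if $\log(1/\epsilon)=o(T)$.*

Part (a) includes a fixed absolute error in a sum of $T$ bounded stage rewards, for which $\epsilon$ has order $1/T$.

### 3.1 Recursive Estimation

Write $u_k(s)=\mathbb EU_k(s)$, where the expectation is over the draws of the call.

**Proposition 3.1.** *For every $\ell\ge2$, every $k\ge0$ and every state $s$ of height $h$,*
$$0\le u_k(s)-V(s)\le\rho^k\lambda^{-h}.$$
*A level-$k$ call at height $h$ uses fewer than $m^k\binom{k+h}{k}$ draws.*

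The factor $\ell-1$ in $1-\rho$ is the source of the improvement. At a state whose error is nearly the largest possible, the linear recursion (2.1) shows that the deformed correction has mean $O(e^{-\ell})$. Its certainty equivalent is therefore about $\ell\tau$, although only one successor is sampled at each stage. As a result, about $T\log A/\ell$ levels suffice, and each level multiplies the cost by a polynomial in $\ell$.

**Theorem 3.2.** *Under Assumption 3.1, take*
$$\ell=\Big\lfloor\tfrac12\log\Lambda\Big\rfloor,\qquad K=\Big\lceil\frac{64\,T\log A}{\ell-1}\Big\rceil.$$
*Then $\mathbb P\{|\widehat V-V(s_0)|>\epsilon\}\le2e^{-B^2/2}<1/3$, and $\widehat\pi$ has regret at most $\epsilon$. Both use at most*
$$\exp\Big\{C\,T\log A\,\frac{\log\log\Lambda}{\log\Lambda}\Big\}$$
*draws. No restriction on $A$ is needed.*

### 3.2 Policy Regret

The policy is computed from the deformed recursion but is evaluated by the original terminal outcome. The following bound gives the policy part of Theorem 3.2.

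**Proposition 3.2.** *For every $\ell\ge2$ and $K\ge0$,*
$$V(s_0)-\mathbb E_{\widehat\pi}\,y\le2\rho^K\lambda^{-T}/\theta.$$

The stagewise losses form a geometric series. Passing from value estimation to control therefore costs a factor $2/\theta$, with no additional factor $T$.

### 3.3 Minimax Lower Bound

**Theorem 3.3.** *Under Assumption 3.1, let*
$$\kappa=\Big\lceil\frac{\log(2\Lambda)}{\log A}\Big\rceil,\qquad n=\Big\lfloor\frac{T-1}{7\kappa}\Big\rfloor.$$
*Then $N(T,A,\epsilon)\ge(\kappa+2)^n$. This remains true for programs with finite data spaces and a sampler that accepts arbitrary histories.*

The construction has $n$ blocks. In each block the decision maker selects a candidate and must then guess a correct decision at each of $2\kappa$ test stages. At some test stages the correct decision is determined by the past, and at the others it is drawn afresh. These two cases have very different values, but they can be told apart only by branching the scenario tree at that stage.

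We choose the sets of fresh stages so that any $\kappa$ branchings reveal nothing. Each block then multiplies the necessary number of scenarios by $\kappa+2$. The need to branch at many different stages within a block produces the factor $\log\log\Lambda$.

### 3.4 Scope of the Results

Theorem 3.1 determines $\log N$ up to absolute constants. It does not identify those constants. Our two bounds need not match for large decision sets, although Theorem 3.3 shows that exponentially many scenarios are necessary once $A\ge\Lambda$.

We count samples only. The procedure evaluates all decision sequences on each scenario, so its arithmetic cost is exponential in $T$. The lower bound uses an unstructured outcome function and makes no claim about low-dimensional convex programs.

## Appendices

Appendix A collects technical tools. Appendix B proves the upper bounds, and Appendix C proves the lower bound and completes the proof of Theorem 3.1.

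## A Technical Tools

The function $F_\tau$ is convex and is nondecreasing in each coordinate and in $\tau$. It satisfies $F_\tau(Q)\ge\max_aQ_a$.

For a bounded random variable $Y$, let $\|Y\|$ be the least $\sigma$ such that $\mathbb Ee^{x(Y-\mathbb EY)}\le e^{x^2\sigma^2/2}$ for all real $x$. We use the following standard facts (Boucheron et al., 2013, Chapter 2).

- By Hölder's inequality, $\|Y+Y'\|\le\|Y\|+\|Y'\|$, with no independence required.
- Averaging $m$ independent copies divides $\|Y\|$ by $\sqrt m$.
- If $|Y|\le b$, then $\|Y\|\le b$.
- If $\|Y\|\le\sigma$, then $\mathbb P(|Y-\mathbb EY|>x)\le2e^{-x^2/(2\sigma^2)}$.
- If $\|Y_a\|\le\sigma$ for all $a\in[A]$, then $\mathbb E\max_a(Y_a-\mathbb EY_a)\le\sigma\sqrt{2\log A}$.

**Lemma A.1.** *For every integer $\kappa\ge1$ there are probability laws $\nu_0,\nu_1$ on subsets $S\subseteq[2\kappa]$ with the following properties.*

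*(a) Under $\nu_0$, $|S|\ge\kappa$ almost surely.*

*(b) $\nu_1(\{\varnothing\})\ge9^{-\kappa}$.*

*(c) For every $J\subseteq[2\kappa]$ with $|J|\le\kappa$, the law of $S\cap J$ is the same under $\nu_0$ and $\nu_1$.*

*Proof.* For any set function $f$, Möbius inversion gives
$$f(\varnothing)=\sum_{R\subseteq[2\kappa]}\ \sum_{R'\subseteq R}(-1)^{|R\setminus R'|}f([2\kappa]\setminus R').$$
If $f(S)$ depends only on $S\cap J$, the inner sum vanishes unless $R\subseteq J$. Hence, when $|J|\le\kappa$, we have $f(\varnothing)=\int f\,d\mu$ for the signed measure
$$\mu=\sum_{|R|\le\kappa}\ \sum_{R'\subseteq R}(-1)^{|R\setminus R'|}\delta_{[2\kappa]\setminus R'}.$$
This measure does not depend on $J$. It is supported on sets of size at least $\kappa$ and has total variation at most $3^{2\kappa}$. Taking $f=1$ shows that its total mass is one.

Let $\mu=\mu_+-\mu_-$ be its Jordan decomposition, and let $M_+\le9^\kappa$ be the mass of $\mu_+$. Then $\nu_0=\mu_+/M_+$ and $\nu_1=(\delta_\varnothing+\mu_-)/M_+$ satisfy (a)–(c). ∎

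## B Proofs for the Upper Bounds

### B.1 Properties of the Recursion

**Lemma B.1.** *The following hold at every state $s$, where $h$ denotes its height.*

*(a) For $k\ge0$, $U_k\ge y$ if $h=0$, and $U_k\ge F_{\tau_{k+1,h}}(Q_k)$ if $h\ge1$. For $k\ge1$, $0\le X_k\le\ell\tau_{k,h}$. For $k,h\ge1$, $\bar U_k\ge F_{\tau_{k,h}}(\bar Q_k)$.*

*(b) Whenever these quantities are defined, $\mathbb EX_k=u_{k-1}-u_k$ and $\mathbb EQ_{k,a}=P_au_k$. Moreover, $u_k\ge V$.*

*(c) For $k,h\ge1$, each of $\|\bar U_k\|$, $\|\bar Q_{k,a}\|$ and $\|\bar Q_{k,a}-\bar U_k\|$ is at most $\tau_{k,h}$.*

*Proof.* (a) At height zero the claims follow from $U_0=1\ge y$ and the definition. At level zero and $h\ge1$,
$$F_{\tau_{1,h}}(Q_0)=\lambda^{-h}\big(\lambda+B^{-1}\log A\big)\le\lambda^{-h}=U_0.$$
Now induct on $k$ and, for fixed $k$, on $h$. Write $\tau=\tau_{k,h}$. Each level-$(k-1)$ call satisfies $U_{k-1}\ge F_\tau(Q_{k-1})$, so convexity gives $\bar U_k\ge F_\tau(\bar Q_k)$. Since $X'\ge0$, we also have $\bar U_k\ge F_\tau(Q_k)$. Then (2.2) gives $0\le X_k\le\ell\tau$ and $U_k\ge F_\tau(Q_k)\ge F_{\tau_{k+1,h}}(Q_k)$.

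(b) The first identity is immediate. The second holds at level zero, and by induction
$$\mathbb EQ_{k,a}=P_au_{k-1}-P_a(u_{k-1}-u_k)=P_au_k.$$
By (a), $U_k\ge Q_{k,a}$ for every $a$, so $u_k\ge\max_aP_au_k$. Since $u_k\ge y$ at height zero, induction on the height gives $u_k\ge V$.

(c) At $k=1$ the three variables are constant. At level $k+1$, each is an average of $m$ independent copies of its level-$k$ version plus a further term. That term is $-X_k$, $-X'_a$ or $X_k-X'_a$, respectively. By (a) and $\tau_{k,h-1}\le\tau_{k,h}$, it is bounded in absolute value by $\ell\tau_{k,h}$. The new seminorm is therefore at most
$$(1+\ell)\tau_{k,h}/\sqrt m=\tau_{k,h}/2\le\tau_{k+1,h}.\qquad∎$$

The next lemma is the main step. It bounds the deformed correction by a linear function of the distance from the worst permitted error.

**Lemma B.2.** *Fix $k\ge1$. Suppose that $u_{k-1}-V\le B\tau_{k,h}$ at every state of every height $h$. Define*
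$$r(s)=B-\frac{u_{k-1}(s)-V(s)}{\tau_{k,h}}\in[0,B],\qquad Z(s)=\exp\Big\{-\frac{X_k(s)}{\tau_{k,h}}\Big\},\qquad w(s)=\mathbb EZ(s).$$
*Then $w(s)\le5\{r(s)+\beta\}/B$ at every state.*

*Proof.* We induct on the height. At height zero, $Z=\exp\{-\min(\ell,B-r)\}$. If $B-r\ge\ell$, then $w=\theta=2\beta/B$. Otherwise $r>B-\ell\ge B/5$, and $w\le1\le5r/B$.

Now let $h\ge1$ and $\tau=\tau_{k,h}$.

**Step 1: The deformed recursion.** Let $Z'_a=\exp(-X'_a/\tau_{k,h-1})$. Since $\tau_{k,h-1}=\lambda\tau$, equations (2.1) and (2.2) give
$$Z(s)=\max\Big\{\theta,\ \sum_ae^{(\bar Q_{k,a}-\bar U_k)/\tau}(Z'_a)^\lambda\Big\}.$$
Put $p_a=\mathbb Ee^{(\bar Q_{k,a}-\bar U_k)/\tau}>0$. By Lemma B.1(a), $\sum_ap_a\le1$. Define
$$\psi=-\log\sum_ap_a\ge0,\qquad\pi_a=e^\psi p_a,$$
so that $\pi$ is a probability vector.

The vector $Z'$ is independent of $(\bar U_k,\bar Q_k)$, and $\mathbb EZ'_a=P_aw(s)$. Concavity gives $z^\lambda\le\lambda z+\theta$ for $z\ge0$. Bounding the maximum by a sum, we obtain
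$$w(s)\le2\theta+\lambda e^{-\psi}\sum_a\pi_aP_aw(s).\tag{B.1}$$

**Step 2: Comparison with the original scale.** By Lemma B.1(b) and (c),
$$\log p_a\le\frac{P_au_{k-1}(s)-u_{k-1}(s)}{\tau}+\frac12.$$
Substitute $\log p_a=\log\pi_a-\psi$ and average over $\pi$. The entropy of $\pi$ is at most $\log A$, and $\frac12+\log A\le\beta$. Hence
$$u_{k-1}(s)-\sum_a\pi_aP_au_{k-1}(s)\le\tau(\psi+\beta).$$
We also have $V(s)\ge\sum_a\pi_aP_aV(s)$. At successor states, $u_{k-1}-V=\lambda\tau(B-r)$. Subtracting and dividing by $\tau$ gives
$$B-r(s)\le\psi+\beta+\lambda B-\lambda\sum_a\pi_aP_ar(s).$$
Since $(1-\lambda)B=2\beta$, this is
$$\lambda\sum_a\pi_aP_ar(s)+\beta\le r(s)+\psi.\tag{B.2}$$

**Step 3: Completing the induction.** Insert the induction hypothesis into (B.1) and apply (B.2). Using $2\theta=4\beta/B$, $\psi e^{-\psi}\le1$ and $\beta\ge5$, we get
$$w(s)\le2\theta+\frac5Be^{-\psi}\{r(s)+\psi\}\le\frac{4\beta+5r(s)+5}{B}\le\frac{5\{r(s)+\beta\}}{B}.\qquad∎$$

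### B.2 Proofs for Estimation and Policy Regret

**Proof of Proposition 3.1.** The lower bound is Lemma B.1(b). The upper bound holds at $k=0$ because $V\ge0$. Suppose it holds at level $k-1$. This is the hypothesis of Lemma B.2, since $B\tau_{k,h}=\rho^{k-1}\lambda^{-h}$. By Jensen's inequality and $B/(5\beta)=2e^\ell/5\ge e^{\ell-1}$,
$$\frac{u_{k-1}-u_k}{\tau_{k,h}}=\mathbb E(-\log Z)\ge-\log w\ge\log\frac{B}{5\beta}-\log\Big(1+\frac r\beta\Big)\ge\ell-1-r.$$
Therefore
$$u_k-V\le\tau_{k,h}\{(B-r)-(\ell-1-r)\}=\rho B\tau_{k,h}=\rho^k\lambda^{-h}.$$

Let $D_k(h)$ be one plus the number of draws in a level-$k$ call. Then $D_0(h)=D_k(0)=1$, and for $k,h\ge1$,
$$D_k(h)=mD_{k-1}(h)+D_k(h-1)+1-m\le mD_{k-1}(h)+D_k(h-1).$$
Pascal's identity gives $D_k(h)\le m^k\binom{k+h}{k}$. ∎

**Proof of Proposition 3.2.** Fix a state $s$ of height $h\ge1$. Let $a^*$ be an optimal decision and $\widehat a$ the decision chosen by $\widehat\pi$. By Lemma B.1 and Proposition 3.1,
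$$\begin{aligned}
V(s)&\le P_{a^*}u_K(s)=\mathbb E\bar Q_{K+1,a^*}\le\mathbb E\bar Q_{K+1,\widehat a}\\
&\le\mathbb EP_{\widehat a}u_K(s)+\tau_{K+1,h}\sqrt{2\log A}\\
&\le\mathbb EP_{\widehat a}V(s)+2\rho^K\lambda^{-h}.
\end{aligned}$$
The last line uses $B\ge\sqrt{2\log A}$. The policy's draws are independent of the future data given the current history. We may therefore sum these inequalities along its trajectory, which bounds the regret by
$$2\rho^K\sum_{h=1}^T\lambda^{-h}\le2\rho^K\lambda^{-T}/\theta.\qquad∎$$

**Proof of Theorem 3.2.** We have $\lambda^{-T}\le e^{2\theta T}$ and $\rho^K\le e^{-K(\ell-1)/B}\le e^{-4\theta T}$. Since $e^\ell\le\sqrt\Lambda$ and $\log(1/\epsilon)\ge1$,
$$2\theta T\ge2\sqrt\Lambda\log(1/\epsilon)\ge\log(1/\epsilon)+\sqrt\Lambda\ge\log(1/\epsilon)+\ell+1.$$
It follows that
$$\rho^K\lambda^{-T}\le\theta\epsilon/2.$$
Proposition 3.2 now bounds the regret by $\epsilon$. The estimator $\widehat V$ has bias at most $\epsilon/2$ by Proposition 3.1. By Lemma B.1(c), $\|\widehat V\|\le\tau_{K+1,T}\le\epsilon/(2B)$. This gives the stated probability bound.

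Either task uses at most $Tm^{K+1}\binom{K+T}{K}$ draws. Since $T/K\le\ell$, the logarithm of this number is at most
$$\log T+(K+1)\log m+K\log\{e(1+\ell)\}.$$
Because $T\ge e^{2\ell}$, we have $\log T\le K\le CT\log A/\ell$. The display is therefore at most $CT\log A\,(\log\ell)/\ell$, as required. ∎

## C Proofs for the Lower Bound

Let $\kappa$ and $n$ be as in Theorem 3.3, and put $q=A^{-\kappa}\le1/(2\Lambda)$. For $\Lambda_0$ large enough, $n\ge1$ and $q\le1/10$.

### C.1 Construction

**Stages.** At the first stage, decision $1$ *enters*. Any other decision yields a constant outcome $v^\dagger$, specified in Section C.2. There follow $n$ blocks of $7\kappa$ stages, and any remaining stages are irrelevant to the outcome.

The first $5\kappa$ decisions of a block select a *candidate* $\gamma\in[A]^{5\kappa}$. The last $2\kappa$ stages are *test stages*. At each test stage the datum is a uniform label in $[M]$, for a large integer $M$. At all other stages it is constant. Data histories thus correspond to the nodes of an $M$-ary tree of depth $2\kappa n$.

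A node of depth $2\kappa i$ is a *boundary node of index $i$*. It carries a *type vector* $z_v$, which assigns a type $z_v(g)\in\{0,1\}$ to each sequence $g$ of decisions in the first $i$ blocks. The single type at the root is the hypothesis $\omega\in\{0,1\}$.

**Latent variables.** The remaining types are generated block by block. Fix a boundary node $v$ of index $i<n$. Independently for every pair $(g,\gamma)$, draw the following mutually independent variables.

- At $v$, draw a *pattern* $S(g,\gamma)\sim\nu_{z_v(g)}$, using the laws of Lemma A.1.
- At each node $x$ that is $0,\dots,2\kappa-1$ levels below $v$, draw a uniform $\alpha_x(g,\gamma)\in[A]$.
- At each node $x$ that is $1,\dots,2\kappa$ levels below $v$, draw a uniform $\alpha'_x(g,\gamma)\in[A]$.

For a node $x$ that is $j\ge1$ levels below $v$, with parent $x^-$, define the *correct decision*
$$b_x(g,\gamma)=\begin{cases}\alpha_{x^-}(g,\gamma),&j\notin S(g,\gamma),\\ \alpha'_x(g,\gamma),&j\in S(g,\gamma).\end{cases}$$
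If $x_1,\dots,x_{2\kappa}$ is the path from $v$ to a boundary node $v'=x_{2\kappa}$ of index $i+1$, set
$$z_{v'}(g,\gamma,a_1,\dots,a_{2\kappa})=\mathbf 1\{a_j=b_{x_j}(g,\gamma)\text{ for all }j\}.$$
Given the type vectors of index $i$, the draws in different subtrees are independent.

**The program.** All latent variables are drawn once and then held fixed. At the last test stage, the datum includes the type vector $z_v$ of the leaf $v$ that is reached. The outcome after entering is $z_v(g)$, where $g$ is the sequence of block decisions. No other latent variable is displayed.

For each $\omega$, this defines a prior over programs. All of these programs have the same outcome function, and only the law of the data varies.

### C.2 Separation of the Values

The *latent state* $L_x$ of a node $x$ consists of $\omega$ and all variables drawn at $x$ and its ancestors. Along any path these states form a finite Markov chain whose law does not depend on $M$. The *latent program* is the program that has this chain as its data process.

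**Lemma C.1.** *There are constants $v^\dagger\in[0,1]$ and $\G\ge5\epsilon$, independent of $M$, with the following properties. If $\omega=0$, the value of entering the latent program is at most $v^\dagger-\G/2$. If $\omega=1$, it equals $v^\dagger+\G/2$ with prior probability at least $1-q$. As $M\to\infty$, the value of entering the actual program converges in $L^1$ to that of the latent program.*

*Proof.* In the latent program, let $v^{(i)}_z$ be the optimal value of a decision sequence of type $z$ at a boundary node of index $i$, averaged over the variables drawn there for the next block. Then $v^{(n)}_z=z$. Put $\Delta_i=v^{(i)}_1-v^{(i)}_0$. We show by backward induction that $\Delta_i\ge(1-2q)^{n-i}$.

Consider a sequence $g$ at a boundary node of index $i<n$. After choosing the candidate $\gamma$, the decision maker knows the correct decision at each test stage outside $S(g,\gamma)$. At each stage inside $S(g,\gamma)$, any guess is correct with probability $1/A$. The next block's variables are drawn after the last decision of the current block, so the expected continuation value depends only on the resulting type. Since $\Delta_{i+1}>0$, the optimal value is
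$$v^{(i+1)}_0+R\,\Delta_{i+1},\qquad R=\max_\gamma A^{-|S(g,\gamma)|}.\tag{C.1}$$
For type $0$, Lemma A.1(a) gives $R\le q$. For type $1$, we have $R=1$ unless no pattern is empty. By Lemma A.1(b), the probability of that event is at most
$$(1-9^{-\kappa})^{A^{5\kappa}}\le\exp(-A^\kappa)\le q.$$
Hence $\Delta_i\ge(1-2q)\Delta_{i+1}$, which completes the induction.

Apply (C.1) at the root, and set $\G=(1-q)\Delta_1$ and $v^\dagger=v^{(1)}_1-\G/2$. This gives the two claims about the value of entering. Since $n\le T/7$, $q\le1/(2\Lambda)$ and $\epsilon\le1/10$,
$$\G\ge(1-2q)^n\ge e^{-4qn}\ge\epsilon^{2/7}\ge5\epsilon.$$

For the convergence claim, let $e_t$ be the expected absolute difference between the actual and latent values after stage $t$. Here the expectation is conditional on the latent state, and we maximize over latent states and decision sequences. Then $e_T=0$. In the actual program, the conditional expectation at a test stage is an average over $M$ children, whose latent states are conditionally i.i.d. Bounding a maximum over decisions by a sum gives $e_t\le A(e_{t+1}+M^{-1/2})$, and this also holds at stages with constant data. Thus $e_1\to0$ as $M\to\infty$. ∎

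### C.3 Indistinguishability

**Lemma C.2.** *Let $\mathcal L$ be a fixed set of fewer than $(\kappa+2)^n$ leaves. The joint law of $(z_v)_{v\in\mathcal L}$ is the same under $\omega=0$ and $\omega=1$.*

*Proof.* Call a boundary node of index $i$ *heavy* if at least $(\kappa+2)^{n-i}$ members of $\mathcal L$ lie in its subtree, and *light* otherwise. We prove the following claim by backward induction on $i$: if $v$ is light, the conditional law, given $z_v$, of the type vectors at the members of $\mathcal L$ in its subtree does not depend on $z_v$. The root is light, so the claim implies the lemma.

For $i=n$, a light node is not in $\mathcal L$ and there is nothing to prove. Let $i<n$ and let $v$ be light. Then at most $\kappa+1$ of its descendants of index $i+1$ are heavy.

Condition on the type vectors of all its descendants of index $i+1$. The observations in their subtrees are then independent, and the law in each subtree depends only on the type vector at its root. By induction, there is no such dependence for the light descendants. It therefore suffices to show that the joint law of the type vectors at the heavy descendants does not depend on $z_v$.

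The paths from $v$ to the heavy descendants form a tree $\mathcal T$ with at most $\kappa+1$ leaves. At most $\kappa$ of its nodes have more than one child. Let $J$ be the set of $j\in[2\kappa]$ such that some node of $\mathcal T$ at level $j-1$ has more than one child. Then $|J|\le\kappa$.

The type vectors in question are functions of the correct decisions $b_x(g,\gamma)$ for $x\in\mathcal T\setminus\{v\}$. Given $z_v$, these are independent across pairs $(g,\gamma)$. For one pair, they are independent across levels given the pattern $S$.

At a level $j\notin J$, the nodes of $\mathcal T$ have distinct parents. Their correct decisions are therefore i.i.d. uniform, whether or not $j\in S$. Hence the joint law of the correct decisions depends on $S$ only through $S\cap J$. By Lemma A.1(c), the law of $S\cap J$ does not depend on $z_v(g)$. ∎

### C.4 Proofs of the Main Results

**Proof of Theorem 3.3.** Suppose an algorithm uses fewer than $(\kappa+2)^n$ draws. The labels are uniform and independent of the latent variables, and each draw reveals the type vector of at most one leaf.

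Fix the labels and the algorithm's internal randomness. The probability of any given transcript is then the probability that a fixed set of fewer than $(\kappa+2)^n$ leaves carries specified type vectors. By Lemma C.2, this probability does not depend on $\omega$. Consequently the value estimate, or the policy's first decision, has the same law under both priors.

*Value estimation.* By Lemma C.1, as $M\to\infty$, the optimal value under $\omega=0$ equals $v^\dagger$ with probability $1-o(1)$. Under $\omega=1$ it is at least $v^\dagger+\G/2-o(1)$ with probability at least $1-q-o(1)$. Since $\G/4>\epsilon$, a valid estimator $\widetilde V$ must satisfy
$$\mathbb P_0\{\widetilde V\le v^\dagger+\G/4\}\ge\tfrac23-o(1),\qquad\mathbb P_1\{\widetilde V>v^\dagger+\G/4\}\ge\tfrac23(1-q)-o(1).$$
The two laws are equal and the two events are disjoint. For large $M$ the right-hand sides sum to more than one, which is a contradiction.

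*Policies.* Let $p$ be the common probability of entering. Under $\omega=0$, the prior expected regret is at least $p\G/2-o(1)$. Under $\omega=1$, it is at least $(1-p-q)\G/2-o(1)$. The average of these bounds is
$$(1-q)\G/4-o(1)\ge9\epsilon/8-o(1).$$
For large $M$, some program therefore has regret greater than $\epsilon$. ∎

**Proof of Theorem 3.1.** The upper bound is Theorem 3.2. For the lower bound, the condition $\log A\le\sqrt{\log\Lambda}$ and a large enough $\Lambda_0$ give
$$\sqrt{\log\Lambda}\le\kappa\le\frac{2\log\Lambda}{\log A},\qquad n\ge\frac{T}{28\kappa}.$$
Theorem 3.3 then yields
$$\log N\ge n\log(\kappa+2)\ge c\,T\log A\,\frac{\log\log\Lambda}{\log\Lambda}.\qquad∎$$

**Proof of Corollary 3.1.** In part (a), $T^\delta\le\Lambda\le T$, and Theorem 3.1 applies for large $T$.

In part (b), if $\log(1/\epsilon)=o(T)$, then $\Lambda\to\infty$ and Theorem 3.2 gives $\log N=o(T)$. Otherwise, there is a constant $\Lambda_1\ge\Lambda_0$ such that $\epsilon\le e^{-T/\Lambda_1}$ along a subsequence. The complexity is nonincreasing in $\epsilon$, so we may apply Theorem 3.3 at accuracy $e^{-T/\Lambda_1}$. There $\kappa$ is constant, and so $\log N=\Omega(T)$ along the subsequence. ∎

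*Notation in Appendix C: the symbol $\G$ stands for the value gap $\Gamma$ of Lemma C.1.* $\newcommand{\G}{\Gamma}$
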